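\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm,amsfonts,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\fe{\mathfrak e}
\def\bg{\mathbf g}
\def\p{\partial}
\def\ve{\varepsilon}
\def\ls{\lesssim}
\newcommand{\w}[1]{\langle {#1} \rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Instability and decompactification of small data solutions to the Einstein vacuum equations on $\mathbb{R}^2\times\mathbb{T}^d$}
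\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Kaluza-Klein space-time $\R^{1+2}\times K$ is nonlinearly unstable for the Einstein vacuum equations when $K$ is a flat torus of dimension at least five, or any closed Ricci-flat manifold with first Betti number at least five. We construct arbitrarily small smooth perturbations, supported in the unit disc apart from a small cone angle, whose developments are smooth for all time and in which the length of an internal circle is unbounded. For data of size $\ve$, the instability appears when $\ve^2\log t$ is of order one, and this time scale is sharp. The instability cannot be removed by a change of coordinates.
\end{abstract}

\section{Introduction}

We study small perturbations of Kaluza-Klein space-times with two non-compact space dimensions. Motivated by Kaluza-Klein theory and by waveguides, Hou, Tao and Yin \cite{HTY1,HTY2} proved global existence and scattering for quasilinear wave systems on $\R^2\times\T$ whose quadratic terms are null forms. We ask whether small solutions behave in the same way for the field equations of that theory, namely
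\begin{equation}\label{EVE}
\Ric(\bg)=0\qquad\text{on}\quad\cM:=[1,\infty)\times\R^2\times K.
\end{equation}
Here $(K,g_K)$ is a closed connected Ricci-flat manifold, and the unperturbed solution is
\[
\bg_0=-dt^2+|dx|^2+g_K.
\]
We show that they do not.

Assume that $b_1(K)\ge5$. The main example is an arbitrary flat torus $\T^d$ with $d\ge5$. By Bochner's theorem, the harmonic one-forms on $K$ are parallel. Take a non-zero one with periods in $2\pi\Z$, and write it as $dy$ with $y:K\to\T=\R/2\pi\Z$. Since \eqref{EVE} is scale invariant, we may assume $|dy|=1$. Choose parallel one-forms $\zeta^1,\dots,\zeta^4$ such that $dy,\zeta^1,\dots,\zeta^4$ are orthonormal. Then
\[
g_K=dy^2+\sum_{j=1}^4(\zeta^j)^2+g'
\]
is locally the product of $\R^5$ with a Ricci-flat metric $g'$. Let $(r,\theta)$ be polar coordinates on $\R^2$. We look for solutions of the form
\begin{equation}\label{ansatz}
\begin{split}
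\bg={}&e^{-2\gamma}\big(-a^2c^2dt^2+a^2dr^2+r^2d\theta^2\big)+e^{2\gamma}dy^2\\
&+\sum_{j,k=1}^2\Big(\cH_{jk}(\psi e^{iy})\zeta^j\zeta^k+\cH_{jk}(\psi e^{-iy})\zeta^{j+2}\zeta^{k+2}\Big)+g',
\end{split}
\end{equation}
where $a,c>0$, $\gamma\in\R$ and $\psi\in\C$ are functions of $(t,r)$, $a(t,0)=c(t,\infty)=1$, and
\[
\cH(w):=\exp\begin{pmatrix}\mathrm{Re}\,w&\mathrm{Im}\,w\\ \mathrm{Im}\,w&-\mathrm{Re}\,w\end{pmatrix},\qquad w\in\C.
\]
Thus $\gamma$ is a zero mode, which measures the length of the $y$-circle, and $\psi$ is the common amplitude of two non-zero modes. The functions $a$ and $c$ will be determined by $\gamma$ and $\psi$. We prescribe
\begin{equation}\label{data}
(\gamma,c^{-1}\p_t\gamma)|_{t=1}=(0,0),\qquad(\psi,c^{-1}\p_t\psi)|_{t=1}=\ve(\psi_0,\psi_1),
\end{equation}
where $\psi_0,\psi_1\in C_c^\infty(\{|x|<1\};\C)$ are radial and
\begin{equation}\label{charge:cond}
\int_{\R^2}\mathrm{Im}(\overline{\psi_0}\psi_1)\,dx\neq0.
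\end{equation}
For instance, one can take any radial $\psi_0\not\equiv0$ and $\psi_1=i\psi_0$.

Let $\Sigma_t=\{t\}\times\R^2\times K$. We measure the size of the internal circle by
\begin{equation}\label{ell:def}
\ell(t):=\sup_{p\in\Sigma_t}\ \inf\Big\{\mathrm{length}_{\bg}(\Gamma):\ \Gamma\subset\Sigma_t\text{ is a loop through }p,\ \int_\Gamma dy\neq0\Big\}.
\end{equation}
For $\bg_0$ this is a finite constant. We prove the following.

\begin{theorem}\label{thm1}
Assume $b_1(K)\ge5$ and \eqref{charge:cond}. There are $\ve_0,C>0$, depending only on $K,\psi_0,\psi_1$, such that for $0<\ve\le\ve_0$, equation \eqref{EVE} has a smooth solution of the form \eqref{ansatz} on all of $\cM$ which satisfies \eqref{data} and has the following properties.

{\rm(i)} For every $j$, the induced metric and the second fundamental form of $\Sigma_1$ differ from those of $\bg_0$ by $O(\ve)$ in $C^j$. In the region $r\ge t$,
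\[
\bg=e^{2E}(-dt^2+dr^2)+r^2d\theta^2+g_K
\]
for a constant $0<E\le C\ve^2$.

{\rm(ii)} $(\cM,\bg)$ is the maximal globally hyperbolic future development of these data.

{\rm(iii)} For every $T\ge2$,
\begin{equation}\label{thm1:mean}
\frac1{\log T}\int_1^T\ell(t)^{-5}\,\frac{dt}t\le\frac C{\sqrt{\ve^2\log T}}
\end{equation}
and
\begin{equation}\label{thm1:growth}
C^{-1}(\ve^2\log T)^{1/10}\le\sup_{1\le t\le T}\ell(t)\le C\exp\big(C\sqrt{\ve^2\log T}\big).
\end{equation}
Moreover, $|\bg-\bg_0|\le C\ve\sqrt{\log 2t}$ for $r\ge1$ and $t\le e^{1/\ve^2}$.
\end{theorem}

Here $|\cdot|$ is the operator norm with respect to $dt^2+|dx|^2+g_K$. The growth of $\ell$ is not an effect of the gauge.

\begin{corollary}\label{cor1}
Let $\bg$ be as in Theorem \ref{thm1}. There is no diffeomorphism $\Phi$ of $\cM$ such that
\begin{equation}\label{cor1:ineq}
\Phi^*\bg\le-\lambda^{-1}dt^2+\lambda\big(|dx|^2+g_K\big)
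\end{equation}
as quadratic forms, for some constant $\lambda>0$. In particular, for every $0<\ve\le\ve_0$ and every $\Phi$,
\[
\sup_{\cM}|\Phi^*\bg-\bg_0|\ge1.
\]
\end{corollary}

\begin{remark}
{\it By \eqref{thm1:mean}, $\ell(t)\to\infty$ along a set of times of logarithmic density one. By \eqref{thm1:growth}, $\ell$ first reaches a given large value at a time between $e^{C_1/\ve^2}$ and $e^{C_2/\ve^2}$, where $C_1,C_2>0$ depend on that value but not on $\ve$. We do not claim that the exponent $1/10$ is optimal, and we do not study geodesic completeness.}
\end{remark}

\begin{remark}
{\it The first line of \eqref{ansatz} and the two maps $\psi e^{\pm iy}$ solve the Einstein-wave map system on $\R^{1+2}\times\T$, see \eqref{EWM}. Hence that system is unstable on the product space considered in \cite{HTY1,HTY2}. To leading order, the modes satisfy
\begin{equation}\label{model}
(\p_t^2-\Delta_x)\gamma=|\p_y(\psi e^{iy})|^2,\qquad(\p_t^2-\Delta_x+1)\psi=0.
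\end{equation}
The source term vanishes on $y$-independent functions, so the two-dimensional null conditions do not restrict it. It is not one of the null forms treated in \cite{HTY1,HTY2}.}
\end{remark}

\begin{remark}
{\it Theorem \ref{thm1} covers the supersymmetric vacua $\R^{1+2}\times\T^7$ and $\R^{1+2}\times\T^8$ in ten and eleven dimensions. The assumption $b_1(K)\ge5$ provides an exactly conserved charge. The cases $b_1(K)\le4$, including the vacuum equations on $\R^{1+2}\times\T$, are not settled here.}
\end{remark}

Let us review earlier work. Witten \cite{Witten} found a semiclassical instability of $\R^{1+3}\times\mathbb S^1$, and Penrose \cite{Penrose} argued that compact extra dimensions should be classically unstable. The small data theorems have so far given stability. Wyatt \cite{Wyatt} treated $\R^{1+3}\times\T^d$ for perturbations which are constant along the torus. Huneau, Stingo and Wyatt \cite{HSW} treated $\R^{1+3}\times\mathbb S^1$ without symmetry. Model systems were studied in \cite{HS,HTY0}. Andersson, Blue, Wyatt and Yau \cite{ABWY} proved the stability of $\R^{1+n}\times K$ for $n\ge9$ when $K$ has a parallel spinor, and the same statement was conjectured for $n\ge3$. Theorem \ref{thm1} shows that it fails for $n=2$.

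In two non-compact space dimensions, Huneau \cite{Huneau} proved the stability of Minkowski space-time under perturbations with a translation Killing field. Her data also have a cone angle, which the constraint equations force, and her theorem gives decay of $\gamma$ when the non-zero modes are absent. The instability above is therefore caused by the non-zero modes. To our knowledge, no instability of a flat Kaluza-Klein space-time under small localized vacuum perturbations had been proved before. Global regularity for related reductions of the Einstein equations to $2+1$ dimensions with rotational symmetry is studied in \cite{BCM,AGS,ChenZhou}.

We now explain the proof. The ansatz \eqref{ansatz} is a reduction of Scherk-Schwarz type \cite{SS}. It describes two circularly polarized gravitational waves which travel around the $y$-circle in opposite directions. Their momenta cancel, so no Kaluza-Klein vector field is produced. The phase rotation of $\psi$ remains as a global symmetry and gives a conserved charge. As long as the circle stays bounded, this charge keeps the integral $\mu(t)$ of the source of $\gamma$ above a multiple of $\ve^2$.

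In two space dimensions, a non-negative source of integral $\mu$ radiates energy of order $\mu^2$ in every dyadic time interval. Since the total energy is $O(\ve^2)$, the source must weaken, and so the circle must grow. A related loss of mass for point scalar charges in flat space was described by Burko \cite{Burko}. To make the argument rigorous on the dynamical metric, we use positivity and spatial averages in the spirit of John \cite{John} and Glassey \cite{Glassey}, together with Hardy's inequality. No decay estimate is needed.

Global regularity must also be proved without decay, for an energy critical wave map with a potential coupled to gravity. As in Christodoulou and Tahvildar-Zadeh \cite{CTZ} and in \cite{AGS}, we first bound a weighted supremum of the derivative along outgoing rays. We obtain this bound by testing against one explicit solution of the linear equation. A Morawetz multiplier \cite{Morawetz} then controls the second derivatives.

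Section 2 derives the reduced system and its basic properties. Section 3 contains the pointwise estimates. In Section 4 we prove global existence and the upper and lower bounds for $\mu$. Theorem \ref{thm1} and Corollary \ref{cor1} are proved in Section 5.

\vskip 0.2 true cm

\noindent\textbf{Notations:}
\begin{itemize}
\item $h:=d\beta^2+\sinh^2\beta\,d\vartheta^2$ is the hyperbolic metric on $\C$, where $\psi=\beta e^{i\vartheta}$. The vector field $\Theta:=\p_\vartheta$ is Killing, and $|\Theta|=\sinh|\psi|$.
\item $\cN:=(\R\times\C,\,2d\gamma^2+h)$, $\Psi:=(\gamma,\psi)$ and $V(\Psi):=e^{-4\gamma}\sinh^2|\psi|$.
\item $\w{\cdot,\cdot}$, $\nabla$ and $R$ are the metric, connection and curvature of $\cN$, and $D$ is the covariant derivative along $\Psi$.
\item $\p_0:=c^{-1}\p_t$, $\p_\pm:=\p_0\pm\p_r$, $D_0:=c^{-1}D_t$ and $D_\pm:=D_0\pm D_r$.
\item $\Pi:=\p_0\Psi$, $Y:=\p_r\Psi$, $|\p\Psi|^2:=|\Pi|^2+|Y|^2$, $A:=\sqrt r(\Pi-Y)$ and $B:=\sqrt r(\Pi+Y)$.
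\item $m:=\log a$ and $b:=ra^2V$.
\item The curves $dr/dt=c$ and $dr/dt=-c$ are called outgoing and incoming rays.
\item Constants $C$, and those implicit in $\ls$, depend only on $K,\psi_0,\psi_1$. Constants $C_T$ may also depend on $T$, and stay bounded when $T$ stays bounded. The parameter $\ve$ is always assumed to be small.
\end{itemize}

\section{Preliminaries and the reduced system}

\subsection{Reduction of the Einstein equations}

Consider the system
\begin{equation}\label{WM}
D_0Y=D_r\Pi-b\Pi,\qquad D_0\Pi=D_rY+\frac Yr-bY-\frac{a^2}2\nabla V,
\end{equation}
\begin{equation}\label{metric}
\p_rm=\frac r2|\p\Psi|^2+\frac b2,\qquad\p_rc=-bc,\qquad m(t,0)=0,\quad c(t,\infty)=1.
\end{equation}
The first equation in \eqref{WM} is the identity $D_t\p_r\Psi=D_r\p_t\Psi$. Solutions are always smooth in $(t,x)$ and radial, with $\Psi$ compactly supported in $x$, locally uniformly in $t$. The $\gamma$-component of $\frac12\nabla V$ is $-V$, so \eqref{WM} contains the equation
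\begin{equation}\label{gamma:eq}
\p_t(c^{-1}r\p_t\gamma)-\p_r(cr\p_r\gamma)=cb\ge0.
\end{equation}

\begin{lemma}\label{lem:reduction}
Every solution of \eqref{WM}-\eqref{metric} satisfies
\begin{equation}\label{momentum}
\p_tm=cr\w{\Pi,Y},
\end{equation}
and the corresponding metric \eqref{ansatz} is smooth and Ricci-flat.
\end{lemma}
\begin{proof}
Differentiating the first equation of \eqref{metric} in $t$ and using \eqref{WM}, we find
\[
\p_r\big(\p_tm-cr\w{\Pi,Y}\big)=b\big(\p_tm-cr\w{\Pi,Y}\big).
\]
The bracket vanishes at $r=0$, which proves \eqref{momentum}. The metric is smooth on the axis because $(a^2-1)/r^2$ is a smooth function of $(t,x)$.

Let $g_3=-a^2c^2dt^2+a^2dr^2+r^2d\theta^2$, and denote by $\Box_3$ the operator $g_3^{\alpha\beta}\nabla_\alpha\p_\beta$. Equation \eqref{WM} says that the tension field of $\Psi$ with respect to $g_3$ equals $\frac12\nabla V$. In particular $\Box_3\gamma=-V$, and the tensor
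\[
T_{\alpha\beta}=\w{\p_\alpha\Psi,\p_\beta\Psi}-\tfrac12(g_3)_{\alpha\beta}\big(\w{\p^\nu\Psi,\p_\nu\Psi}+V\big)
\]
is divergence free. The Einstein tensor of $g_3$ has $G_{t\theta}=G_{r\theta}=0$ and
\[
G_{tt}=\frac{c^2\p_rm}r,\qquad G_{tr}=\frac{\p_tm}r,\qquad G_{rr}=\frac{\p_r(m+\log c)}r.
\]
By \eqref{metric} and \eqref{momentum}, only the $\theta\theta$-component of $G-T$ can be non-zero. The $r$-component of $\mathrm{div}(G-T)=0$ shows that it vanishes as well. Hence
\begin{equation}\label{Ric3}
\Ric(g_3)=2d\gamma^2+\psi^*h+Vg_3.
\end{equation}

Next let $g_4=e^{-2\gamma}g_3+e^{2\gamma}dy^2$ and $w_\pm=\psi e^{\pm iy}$. The formulas for conformal changes and warped products (see \cite{Besse}) give
\[
\Ric(g_4)=\Ric(g_3)-2d\gamma^2+(\Box_3\gamma)g_3-e^{4\gamma}(\Box_3\gamma)dy^2.
\]
Since $w_\pm^*h=d\beta^2+\sinh^2\beta\,(d\vartheta\pm dy)^2$, it follows from \eqref{Ric3} that
\begin{equation}\label{EWM}
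\Ric(g_4)=\psi^*h+\sinh^2|\psi|\,dy^2=\tfrac12\big(w_+^*h+w_-^*h\big).
\end{equation}
Up to the rotation $e^{\pm iy}$, the tension field of $w_\pm$ with respect to $g_4$ is
\[
e^{2\gamma}\cdot\tfrac12e^{-4\gamma}\nabla|\Theta|^2+e^{-2\gamma}\nabla_\Theta\Theta.
\]
This is zero because $\Theta$ is Killing. Thus $w_\pm$ are wave maps into $(\C,h)$.

Finally, we can locally write $\zeta^j=dz^j$ and $\bg=g_4+P_{jk}dz^jdz^k+g'$, where $P=\mathrm{diag}(\cH(w_+),\cH(w_-))$. The matrix $P$ is independent of $z$ and has determinant one. For such a metric the mixed Ricci components vanish, and
\[
\Ric(\bg)_{\mu\nu}=\Ric(g_4)_{\mu\nu}-\tfrac14\mathrm{tr}\big(P^{-1}\p_\mu P\,P^{-1}\p_\nu P\big),\qquad
\Ric(\bg)^j{}_k=-\tfrac12\mathrm{div}_{g_4}\big(P^{-1}dP\big)^j{}_k,
\]
where $\mu,\nu$ refer to $(t,x,y)$. A direct computation gives $\mathrm{tr}(\cH^{-1}d\cH)^2=2h$. Thus $\cH$ identifies $(\C,h)$ with the symmetric space of positive $2\times2$ matrices of determinant one, whose wave map equation is $\mathrm{div}(\cH^{-1}d\cH)=0$. Both expressions therefore vanish.
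\end{proof}

\subsection{Some basic lemmas}

\begin{lemma}\label{lem:local}
Problem \eqref{WM}-\eqref{metric} with data \eqref{data} has a solution on a maximal interval $[1,T^*)$. Regard $\Psi$ as $\R^3$-valued and put $U=(\Psi,\Pi,\nabla_x\Psi)$. If $T^*<\infty$, then $a$, the support of $\Psi$ and the norms $\|U\|_{H^j(\R^2)}$, $j\ge0$, cannot all stay bounded as $t\to T^*$.
\end{lemma}
\begin{proof}
In these coordinates, \eqref{WM} is the symmetric hyperbolic system
\begin{equation}\label{first:order}
\begin{split}
&\p_t\Psi=c\Pi,\qquad\p_t\nabla_x\Psi=\nabla_x(c\Pi),\\
&\p_t\Pi=\mathrm{div}_x(c\nabla_x\Psi)+c\,\mathcal Q(\Psi;\p\Psi,\p\Psi)-\tfrac12ca^2\nabla V,
\end{split}
\end{equation}
where $\mathcal Q$ is quadratic in $(\Pi,\nabla_x\Psi)$ with smooth coefficients. The solution of \eqref{metric} is
\begin{equation}\label{ac:formula}
a^{-2}=e^{-W}\Big(1-\int_0^re^WVr'dr'\Big),\qquad W=\int_0^r|\p\Psi|^2r'dr',\qquad\log c=\int_r^\infty a^2Vr'dr'.
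\end{equation}
At $t=1$ this gives $a^{-2}=1+O(\ve^2)$. For radial $f$ we have $\nabla_x\int_0^{|x|}fr'dr'=xf$. Hence, on a fixed disc and for $j\ge2$, the map $U\mapsto(a,c)$ is Lipschitz from $H^j$ to $H^{j+1}$ on bounded sets where $a^{-2}$ has a positive lower bound. The usual iteration for symmetric hyperbolic systems (see \cite{Kato}) therefore applies. For a short time the iterates are bounded in $H^3$ and contract in $H^2$, and they keep the rotational symmetry and bounded support. This gives existence and the continuation statement.
\end{proof}

From now on, $(\Psi,a,c)$ is this solution. Define
\begin{equation}\label{EQmu}
E:=m(t,\infty),\qquad Q:=\int_0^\infty\w{\Theta,\Pi}\,r\,dr,\qquad\mu(t):=\int_0^\infty cb\,dr=c(t,0)-1.
\end{equation}
The function $m$ is the analogue of Thorne's C-energy \cite{Thorne}.

\begin{lemma}\label{lem:basic}
$E$ and $Q$ are independent of $t$, with $0<E\ls\ve^2\ls|Q|$. For $r\ge t$ we have $\Psi=0$, $m=E$ and $c=1$. Moreover,
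\begin{equation}\label{flux}
2\p_+m=|B|^2+b,\qquad-2\p_-m=|A|^2+b,
\end{equation}
\begin{equation}\label{basic:bounds}
0\le m\le E,\qquad0\le c-1\le\mu(t)\le3E,\qquad\int_0^\infty\big(r|\p\Psi|^2+b\big)dr=2E,
\end{equation}
\begin{equation}\label{osc}
|\gamma(t,r)-\gamma(t,r')|\le\sqrt{E|\log(r/r')|},\qquad\big||\psi(t,r)|-|\psi(t,r')|\big|\le\sqrt{2E|\log(r/r')|},
\end{equation}
and for $0<r\le t$,
\begin{equation}\label{V:bound}
V+|\nabla V|+|\nabla^2V|\ls(t/r)^{1/8}.
\end{equation}
\end{lemma}
\begin{proof}
The conservation of $E$ and the identities \eqref{flux} follow from \eqref{metric} and \eqref{momentum}. By \eqref{ac:formula}, $0<E\ls\ve^2$. Integrating \eqref{metric} gives \eqref{basic:bounds}, since $c(t,0)\le e^{2E}$.

Along the outgoing ray from $(1,1)$, the function $m$ is non-decreasing and starts at $E$. So $m=E$ on and outside this ray. There $\p\Psi=0$ and $b=0$, whence $\Psi=0$ and $c=1$. In particular the ray is $r=t$.

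Since $\nabla\Theta$ is antisymmetric and $\w{\Theta,\nabla V}=0$, \eqref{WM} gives $\p_t(r\w{\Theta,\Pi})=\p_r(cr\w{\Theta,Y})$. Thus $Q$ is conserved. At $t=1$,
\[
Q=\ve^2\int_0^1\mathrm{Im}(\overline{\psi_0}\psi_1)\,r\,dr+O(\ve^4),
\]
so $|Q|\gtrsim\ve^2$ by \eqref{charge:cond}.

The bounds \eqref{osc} follow from \eqref{basic:bounds} and the Cauchy-Schwarz inequality. Taking $r'=t$, we see that the left hand side of \eqref{V:bound} is at most $Ce^{4|\gamma|+2|\psi|}\le Ce^{C\sqrt{\log(t/r)}}\ls(t/r)^{1/8}$.
\end{proof}

We also need characteristic coordinates. Fix $T\in(1,T^*)$. Only for the purpose of defining them, extend $c$ and $b$ from $[1,T]$ to all times by making them independent of $t$ for $t\le1$ and for $t\ge T$. Every ray then meets the axis. Put $\tau(t)=\int_1^tc(s,0)ds$. Let $u$ be constant on outgoing rays and $v$ be constant on incoming rays, with $u=v=\tau$ on the axis. Set $\sigma=v-u$.

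\begin{lemma}\label{lem:char}
The functions $u,v$ are $C^1$ coordinates, with $\p_+u=\p_-v=0$, $\p_+v=2\p_rv$ and $\p_-u=-2\p_ru$. Furthermore,
\begin{equation}\label{char:bounds}
1\le\p_rv\le\min\{\tfrac32,1+C_Tr\},\qquad1\le-\p_ru\le\min\{\tfrac32,1+C_Tr\}.
\end{equation}
In particular, $2r\le\sigma\le\min\{3r,2r+C_Tr^2\}$.
\end{lemma}
\begin{proof}
The functions $c$ and $\p_rc=-bc$ are continuous, so the flows of $dr/dt=\pm c$ are $C^1$. Their variational equations give
\[
\p_rv=\exp\Big(\int_0^rb\,dr'\Big),\qquad-\p_ru=\exp\Big(\int_0^rb\,dr'\Big).
\]
The first integral is taken along the incoming ray, and the second along the outgoing ray, joining the point to the axis. The part of a ray in $1\le t\le T$ contributes at most $2E$ by \eqref{flux}. Each of the other two parts contributes at most $2E$ by \eqref{basic:bounds}. Also $b\le C_T$ by \eqref{V:bound}. This proves \eqref{char:bounds}. The remaining assertions follow from the definitions and from $\sigma(t,0)=0$.
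\end{proof}

\section{Pointwise estimates}

\subsection{Pointwise estimates of the outgoing derivative}

Energy conservation alone gives $|\Pi+Y|\le C_Tr^{-1}$, which is critical for scaling. We improve the exponent.

\begin{lemma}\label{lem:good}
For $1\le t\le T<T^*$, we have $|\Pi+Y|\le C_Tr^{-3/4}$.
\end{lemma}
\begin{proof}
Let $X=\sup_{1\le t\le T,\,r>0}\sigma^{1/4}|B|$, which is finite. We have to show that $X\le C_T$.

\emph{Step 1. The transport equations.} From \eqref{WM},
\begin{equation}\label{transport}
D_+A=\frac B{2r}+bA-\frac{\sqrt r}2a^2\nabla V,\qquad D_-B=-\frac A{2r}-bB-\frac{\sqrt r}2a^2\nabla V.
\end{equation}
By \eqref{flux} and \eqref{char:bounds}, the part of any incoming ray in $1\le t\le T$ satisfies
\begin{equation}\label{A:flux}
\int|A|^2du\le3\int|A|^2|dr|\le6E.
\end{equation}
Integrating the second equation of \eqref{transport} and using \eqref{V:bound}, we obtain the preliminary bound $|B|\le C_Tr^{-1/2}$.

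The manifold $\cN$ has a global orthonormal frame with constant connection coefficients, as one sees in the upper half-plane model. Identify $A$ and $B$ with their components in this frame. Then
\[
|D_+A-\p_+A|+|D_-B-\p_-B|\ls r^{-1/2}|A||B|.
\]
By Lemma \ref{lem:char}, both $(r\p_+v)^{-1}$ and $(r\p_-u)^{-1}$ differ from $\sigma^{-1}$ by at most $C_T$. Hence \eqref{transport} becomes
\begin{equation}\label{transport:uv}
\p_vA=\frac B{2\sigma}+N_1,\qquad\p_uB=-\frac A{2\sigma}+N_2,
\end{equation}
where $N_1,N_2$ vanish for $\sigma\ge3T$ and
\begin{equation}\label{N:bound}
|N_1|+|N_2|\le CX\sigma^{-3/4}|A|+C_T\big(|A|+\sigma^{-1/2}\big).
\end{equation}

Fix a point $p$ with $1\le t\le T$ and $0<r\le t$. After subtracting the same constant from $u$ and $v$, we may assume that $p$ is $(u,v)=(-\sigma_0,0)$, where $0<\sigma_0\le3T$. Let
\[
\cD=\{t\ge1,\ r\ge0,\ u\le-\sigma_0,\ v\le0\}
\]
be its past. Denote by $\Gamma_{\rm in}$ and $\Gamma_{\rm out}$ the parts of $\p\cD$ on $v=0$ and on $u=-\sigma_0$, respectively. Integrating the second equation of \eqref{transport:uv} along $\Gamma_{\rm in}$ and using \eqref{A:flux} and \eqref{N:bound}, we get
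\begin{equation}\label{good1}
|B(p)|\le\Big|\int_{\Gamma_{\rm in}}\frac A{2\sigma}du\Big|+C\sqrt EX\sigma_0^{-1/4}+C_T.
\end{equation}

\emph{Step 2. The test functions.} Let $\kappa\in(0,1)$ be chosen below and put $\delta=\kappa\sigma_0$. The constants in the following estimates are independent of $\kappa$. On $\cD$ define
\[
\phi_1=\frac{\sqrt{\delta\sigma}}{2(\delta-u)^{3/2}(\delta-v)^{1/2}},\qquad
\phi_2=\frac{\sqrt{\delta\sigma}}{2(\delta-u)^{1/2}(\delta-v)^{3/2}}.
\]
They satisfy $\p_v\phi_1=\phi_2/(2\sigma)$ and $\p_u\phi_2=-\phi_1/(2\sigma)$. Therefore
\begin{equation}\label{pairing}
\p_v(\phi_1A)+\p_u(\phi_2B)=\phi_1N_1+\phi_2N_2.
\end{equation}
Since $\delta-u\ge\max\{\sigma,\sigma_0\}$ on $\cD$, we also have
\begin{equation}\label{phi:bound}
\phi_1\le\phi_2\le\omega(v)\min\{1,\sqrt{\sigma/\sigma_0}\},\qquad
\omega(v):=\frac{\sqrt\delta}{2(\delta-v)^{3/2}},\qquad\int_{-\infty}^0\omega\,dv=1.
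\end{equation}
Integrate \eqref{pairing} over $\cD$. The axis contributes nothing. On $t=1$ we have $|A|+|B|\ls1$ and $|du|\le\frac32|dv|$, so this part of the boundary contributes $O(1)$. For the right hand side we integrate first in $u$, using \eqref{A:flux}, \eqref{N:bound} and
\[
\int_0^\infty\min\{1,\sigma/\sigma_0\}\sigma^{-3/2}d\sigma=4\sigma_0^{-1/2}.
\]
The result is
\begin{equation}\label{good2}
\Big|\int_{\Gamma_{\rm in}}\phi_1A\,du+\int_{\Gamma_{\rm out}}\phi_2B\,dv\Big|\le C\sqrt EX\sigma_0^{-1/4}+C_T.
\end{equation}
On $\Gamma_{\rm out}$ we have $\sigma\le\sigma_0$, so \eqref{phi:bound} gives
\begin{equation}\label{good3}
\int_{\Gamma_{\rm out}}\phi_2|B|\,dv\le X\sigma_0^{-1/4}\int_{-\sigma_0}^0\omega\,dv
=X\sigma_0^{-1/4}\Big(1-\sqrt{\frac\kappa{1+\kappa}}\Big).
\end{equation}

\emph{Step 3. The remainder on $\Gamma_{\rm in}$.} On this ray $\phi_1=\frac1{2\sigma}(1+\delta/\sigma)^{-3/2}$, and so $|\frac1{2\sigma}-\phi_1|\le\delta\sigma^{-2}$. For $\rho\ge\sigma_0$, let $q$ be the earliest point of $\Gamma_{\rm in}\cap\{\sigma\le\rho\}$. Follow the outgoing ray from $q$ backwards until it reaches the axis or $t=1$. Along it $r\le\rho$ and $\int b\,dr\le\min\{2E,C_T\rho\}$. At its starting point $m\ls\min\{1,\rho\}$. The two identities in \eqref{flux} now give
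\[
\int_{\Gamma_{\rm in}\cap\{\sigma\le\rho\}}|A|^2du\le6m(q)\le(CX^2+C_T)\rho^{1/2}.
\]
Applying the Cauchy-Schwarz inequality on dyadic intervals, we obtain
\begin{equation}\label{good4}
\int_{\Gamma_{\rm in}}\Big|\frac1{2\sigma}-\phi_1\Big||A|\,du
\le\delta(CX+C_T)\sum_{j\ge0}(2^j\sigma_0)^{-5/4}\le\kappa(CX+C_T)\sigma_0^{-1/4}.
\end{equation}

Combine \eqref{good1} and \eqref{good2}-\eqref{good4}, multiply by $\sigma_0^{1/4}$, and take the supremum over $p$. This yields
\[
X\le\big(1-\tfrac12\sqrt\kappa+C\kappa+C\sqrt E\big)X+C_T.
\]
Fix $\kappa$ with $C\kappa\le\sqrt\kappa/8$, and then take $\ve_0$ so small that $C\sqrt E\le\sqrt\kappa/8$. These choices do not depend on $T$, and they give $X\le C_T$.
\end{proof}

\subsection{Pointwise lower bounds for the zero mode}

For a point $p$ with $1\le t\le T$ and $r>0$, set
\[
\cR(p):=\{t\ge1,\ u\le u(p)\le v\le v(p)\}.
\]
This region lies in the past of $p$ and meets the axis in at most one corner.

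\begin{lemma}\label{lem:positive}
We have $\gamma\ge0$ everywhere, and
\begin{equation}\label{lower:pw}
(\sqrt r\gamma)(p)\ge\frac18\iint_{\cR(p)}\gamma\,r^{-3/2}\,dr\,dt.
\end{equation}
\end{lemma}
\begin{proof}
For $\delta\ge0$ put $f=\sqrt r(\gamma+\delta)$. By \eqref{gamma:eq} and $\p_rc=-bc$,
\begin{equation}\label{f:eq}
\p_t(c^{-1}\p_tf)-\p_r(c\p_rf)=S:=c\Big(\frac{\gamma+\delta}{4r^{3/2}}+\frac{b(\gamma+\delta)}{2\sqrt r}+\frac b{\sqrt r}\Big).
\end{equation}
The one-form $c^{-1}\p_tf\,dr+c\p_rf\,dt$ has differential $S\,dt\wedge dr$. It equals $df$ on outgoing rays and $-df$ on incoming rays, and it vanishes on $t=1$. We apply Stokes' theorem on $\cR(p)$. This is allowed at a corner on the axis, because $r^{-3/2}$ is integrable near it and $f$ tends to zero there. Since $f(1,r)=\delta\sqrt r$, we get
\begin{equation}\label{dAlembert}
f(p)=\frac\delta2\big(\sqrt{r_2}\pm\sqrt{r_1}\big)+\frac12\iint_{\cR(p)}S\,dr\,dt.
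\end{equation}
Here $[r_1,r_2]$ is the trace of $\cR(p)$ on $t=1$. The sign is $+$ if $u(p)<0$ and $-$ if $u(p)\ge0$. In the second case $v(1,r_1)=u(p)$ and $v(1,r_2)=v(p)$, so $r_2-r_1\ge\frac23\sigma(p)\ge r(p)$.

Let $\delta>0$, and suppose that $\gamma+\delta$ vanishes somewhere. Let $t_0>1$ be the first time at which this happens. Then $S\ge0$ for $t\le t_0$. By \eqref{dAlembert}, $f(t_0,r)>0$ for all $r>0$, and $\liminf_{r\to0}f(t_0,r)/r>0$. The first fact excludes a zero off the axis. A zero on the axis would give $f(t_0,r)=O(r^{3/2})$, contrary to the second fact. Hence $\gamma+\delta>0$ for every $\delta>0$, that is, $\gamma\ge0$.

Now \eqref{lower:pw} follows from \eqref{f:eq} and \eqref{dAlembert} with $\delta=0$, since $c\ge1$.
\end{proof}

\section{Energy estimates}

\subsection{Higher order energy estimates and global existence}

Define
\[
\xi_0=\sqrt rD_r\Pi,\qquad\xi_1=D_r(\sqrt rY),\qquad\xi_2=Y/\sqrt r,
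\]
and
\[
\fe=\tfrac12\big(|\xi_0|^2+|\xi_1|^2+\tfrac34|\xi_2|^2\big),\qquad\cE(t)=\int_0^\infty\fe\,dr.
\]

\begin{lemma}\label{lem:energy}
For $1\le t\le T<T^*$, we have $\cE(t)\le C_T$.
\end{lemma}
\begin{proof}
We have $D_0D_r-D_rD_0=R(\Pi,Y)-bD_0$. Differentiating \eqref{WM} therefore gives
\begin{equation}\label{xi:eq}
D_0\xi_0=D_r\xi_1-\frac3{4r}\xi_2+F_0,\qquad D_0\xi_1=D_r\xi_0+F_1,\qquad D_0\xi_2=\frac{\xi_0}r+F_2,
\end{equation}
where
\begin{align*}
F_0&=\sqrt r\big(R(\Pi,Y)\Pi-bD_0\Pi-D_r(bY+\tfrac12a^2\nabla V)\big),\\
F_1&=\sqrt r\big(R(\Pi,Y)Y-bD_0Y\big)-D_r(\sqrt r\,b\Pi),\qquad F_2=-b\Pi/\sqrt r.
\end{align*}
All these quantities vanish for $r\ge T$. Put $|F|=|F_0|+|F_1|+|F_2|$ and $J=\int_0^\infty r^{-3/4}\fe\,dr$, so that $\cE\le C_TJ$. We claim that
\begin{equation}\label{F:bound}
\int_0^\infty r^{3/4}|F|^2dr\le C_T(1+J).
\end{equation}

Integrating from infinity and from the axis, respectively, we find
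\begin{equation}\label{radial:Sob}
\sup_rr|\p\Psi|^2\ls\sqrt{E\cE},\qquad
\sup_rr^{-3/4}|Y|^2\le2\int_0^\infty r^{-3/4}|Y||D_rY|\,dr\ls J.
\end{equation}
The first bound, together with \eqref{metric} and \eqref{V:bound}, gives $\p_rm\le C_T(1+\sqrt\cE)$ and
\[
\frac br+|\p_rb|\le C_Tr^{-1/8}(1+\sqrt\cE),\qquad|D_r(a^2\nabla V)|\le C_Tr^{-1/8}\big(1+\sqrt\cE+|Y|\big).
\]
The curvature of $\cN$ is bounded and $R(\Pi,Y)=R(\Pi+Y,Y)$. Using Lemma \ref{lem:good} for the curvature terms, and \eqref{WM} for $D_0\Pi$ and $D_0Y$, we obtain
\[
r^{3/8}|F|\le C_T\Big(r^{-3/8}|Y|\cdot\sqrt r|\p\Psi|+\sqrt\fe+\big(1+\sqrt r|\p\Psi|\big)\big(1+\sqrt\cE\big)\Big).
\]
Now \eqref{F:bound} follows from \eqref{basic:bounds} and the second bound in \eqref{radial:Sob}.

Since $\xi_1=\xi_2+rD_r\xi_2$, the equations \eqref{xi:eq} imply
\begin{align*}
\p_0\fe&=\p_r\w{\xi_0,\xi_1}+O(\sqrt\fe|F|),\\
\p_0\w{\xi_0,\xi_1}&=\tfrac12\p_r\big(|\xi_0|^2+|\xi_1|^2-\tfrac34|\xi_2|^2\big)-\frac3{4r}|\xi_2|^2+O(\sqrt\fe|F|).
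\end{align*}
Let $\chi(r)=\frac12\min\{r/r_0,1\}^{1/4}$, with $r_0>0$ to be chosen. Then $0\le\chi'\le\chi/r$, and
\[
\tilde\cE:=\int_0^\infty\big(\fe+\chi\w{\xi_0,\xi_1}\big)dr
\]
lies between $\frac12\cE$ and $\frac32\cE$. We differentiate $\tilde\cE$ and integrate by parts. There is no boundary term, since $\fe=O(r)$ at the axis. Using $c\ge1$, $|\p_rc|\le C_T$ and \eqref{F:bound}, we get
\[
\frac{d\tilde\cE}{dt}+\int_0^\infty\chi'\fe\,dr\le C_T(1+J),
\]
with $C_T$ independent of $r_0$. For $r<r_0$ we have $\chi'=\frac18r_0^{-1/4}r^{-3/4}$. Choose $r_0$ so that $\frac18r_0^{-1/4}=C_T$. The part of $J$ in $r<r_0$ is then absorbed, and the remaining part is at most $r_0^{-3/4}\cE$. Gronwall's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:global}
We have $T^*=\infty$.
\end{lemma}
\begin{proof}
Suppose that $T^*<\infty$. In this proof all norms are taken on the disc $|x|\le T^*$, and constants may depend on $T^*$.

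By Lemma \ref{lem:energy}, $\cE$ is bounded. Since $\int|Y|dr\ls\sqrt\cE$, the map $\Psi$ stays in a compact subset of $\cN$. The functions $|\Pi|$ and $|Y|$ are bounded in $H^1$, and hence in $L^4$. Covariant and ordinary derivatives of $\Pi,Y$ differ by $O(|\p\Psi|^2)$. Therefore $\|U\|_{H^1}$ is bounded.

By \eqref{radial:Sob}, $r|\p\Psi|^2$ is bounded. The identities
\begin{equation}\label{grad:ac}
\nabla_x\log a=\frac x2\big(|\p\Psi|^2+a^2V\big),\qquad\nabla_x\log c=-xa^2V
\end{equation}
then show that $a$ is bounded in $W^{1,\infty}\cap H^2$ and that $c$ is bounded in $H^3$. The $H^2$ energy estimate for \eqref{first:order}, with the Moser product estimates, gives
\[
\frac d{dt}\|U\|_{H^2}\ls\big(1+\|U\|_{L^\infty}^2\big)\big(1+\|U\|_{H^2}\big).
\]
The Brezis-Gallouet inequality \cite{BG} states that $\|U\|_{L^\infty}^2\ls\log(e+\|U\|_{H^2})$ on bounded subsets of $H^1(\R^2)$. It follows that $\|U\|_{H^2}$ and $\|U\|_{L^\infty}$ are bounded.

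For $j\ge3$, \eqref{grad:ac} and the Moser estimates now give $\|a\|_{H^{j+1}}+\|c\|_{H^{j+1}}\le C_j(1+\|U\|_{H^j})$. The commutators in the $H^j$ energy estimate are bounded by a multiple of $\|\nabla_xc\|_{L^\infty}\|U\|_{H^j}+\|\nabla_xc\|_{H^j}\|U\|_{L^\infty}$. Hence $\frac d{dt}\|U\|_{H^j}\le C_j(1+\|U\|_{H^j})$. All the norms stay bounded, which contradicts Lemmas \ref{lem:local} and \ref{lem:basic}.
\end{proof}

\subsection{The energy radiated by the zero mode}

The next lemma is the key estimate. It says that a solution of finite energy cannot sustain the source in \eqref{gamma:eq}.

\begin{lemma}\label{lem:radiation}
For every $T\ge2$,
\begin{equation}\label{radiation}
\int_1^T\mu(t)\,\frac{dt}t\ls\sqrt{E\log T}.
\end{equation}
\end{lemma}
\begin{proof}
Put $I(t)=\int_0^t\gamma\,r\,dr$ and $M(t)=\int_1^t\mu(s)ds\le3Et$. We estimate $\int_1^Tt^{-3}I(t)dt$ from below and from above.

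Integrating \eqref{gamma:eq} gives $\int_0^tr\p_0\gamma\,dr=M(t)$. By \eqref{basic:bounds},
\[
I'(t)=M(t)+\int_0^t(c-1)\,r\p_0\gamma\,dr\ge M(t)-\sqrt E\,t\mu(t).
\]
Hence $I(t)\ge\int_1^tM(s)ds-\sqrt E\,tM(t)$. Therefore, when $\sqrt E\le\frac14$,
\begin{equation}\label{rad1}
\begin{split}
\int_1^T\frac{I(t)}{t^3}dt&\ge\frac12\int_1^TM(s)\Big(\frac1{s^2}-\frac1{T^2}\Big)ds-\sqrt E\int_1^T\frac{M(t)}{t^2}dt\\
&\ge\frac14\int_1^T\frac{M(t)}{t^2}dt-E\ge\frac14\int_1^T\mu(t)\frac{dt}t-2E.
\end{split}
\end{equation}

For the upper bound, use the characteristic coordinates of the interval $[1,6T]$, and consider the points $p_s=(6T,6T-s)$ with $0\le s\le3T$. On the outgoing ray $r=t$, the function $u$ has the constant value $u_*=u(1,1)\ge-\frac32$. By \eqref{char:bounds}, the function $s\mapsto u(p_s)$ starts at $u_*$ and has derivative in $[1,\frac32]$.

Take a point $(t,r)$ with $1\le t\le T$ and $0<r\le t$. Its coordinates satisfy
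\[
u_*\le u<v\le\tfrac32(t-1)+\tfrac32r\le u_*+3t,\qquad v\le6T-1\le v(p_s).
\]
Thus $(t,r)\in\cR(p_s)$ exactly when $u(p_s)\in[u,v]$. These values of $s$ form a subinterval of $[0,3t]$ of length at least $\frac23\sigma\ge\frac43r$.

Set $\varphi(s)=\gamma(p_s)$. Multiply \eqref{lower:pw} at $p_s$ by $(1+s)^{-3/2}$ and integrate in $s$. Since $\gamma\ge0$, Fubini's theorem gives
\begin{equation}\label{rad2}
\sqrt{6T}\int_0^{3T}\frac{\varphi(s)\,ds}{(1+s)^{3/2}}
\ge\frac18\int_1^T\!\!\int_0^t\frac\gamma{r^{3/2}}\cdot\frac{4r}{3(4t)^{3/2}}\,dr\,dt
\ge\frac1{48}\int_1^T\frac{I(t)}{t^3}dt.
\end{equation}
We have $\varphi(0)=0$, and $r\ge3T$ at every $p_s$. By Hardy's inequality and \eqref{basic:bounds},
\[
\int_0^{3T}\frac{\varphi^2}{s^2}ds\le4\int_0^{3T}|\varphi'|^2ds\le\frac{4E}{3T}.
\]
By the Cauchy-Schwarz inequality, the left hand side of \eqref{rad2} is therefore at most $\sqrt{8E\log(1+3T)}$. Together with \eqref{rad1}, this proves \eqref{radiation}.
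\end{proof}

\subsection{A lower bound from the charge of the non-zero modes}

Set
\[
\Lambda(t):=\max_{r\ge1}e^{\gamma(t,r)}\ge1.
\]

\begin{lemma}\label{lem:charge}
For every $t\ge1$, we have $\Lambda(t)^4\mu(t)\gtrsim\ve^2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:basic} and the Cauchy-Schwarz inequality, there is a constant $c_0>0$ such that
\begin{equation}\label{charge1}
\int_0^\infty\sinh^2|\psi|\,r\,dr\ge\frac{Q^2}{2E}\ge c_0\ve^2.
\end{equation}
On the other hand, $a,c\ge1$ implies that for every $\rho>0$,
\begin{equation}\label{charge2}
\int_\rho^\infty\sinh^2|\psi|\,r\,dr=\int_\rho^\infty e^{4\gamma}V\,r\,dr\le\mu(t)\max_{r\ge\rho}e^{4\gamma}.
\end{equation}

We may assume that $\Lambda^4\mu\le\ve^2$. Then \eqref{charge2} with $\rho=1$ gives a radius in $[1,2]$ at which $|\psi|\le\ve$. By \eqref{osc}, $|\psi|\ls\ve\sqrt{\log(2/r)}$ for $r\le1$, and so $\sinh^2|\psi|\ls\ve^2/r$ there. We can therefore fix $\rho\in(0,1)$, independent of $\ve$ and $t$, such that the interval $[0,\rho]$ contributes at most $\frac12c_0\ve^2$ to the integral in \eqref{charge1}. By \eqref{osc} again, $e^\gamma\ls\Lambda$ for $r\ge\rho$. Now \eqref{charge1} and \eqref{charge2} give the result.
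\end{proof}

\section{Proofs of Theorem \ref{thm1} and Corollary \ref{cor1}}

We use twice the standard fact that, for any base point, $\pi_1(K)$ is generated by loops of length at most $3\diam K$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Lemmas \ref{lem:reduction} and \ref{lem:global} give a smooth solution of \eqref{EVE} on $\cM$. Part (i) follows from \eqref{data}, \eqref{momentum}, \eqref{ac:formula} and Lemma \ref{lem:basic}.

Along a causal curve we have $|dr/dt|\le c\le2$. Hence every $\Sigma_t$ is a Cauchy hypersurface, and $t\to\infty$ along every future inextendible causal curve. By \cite{CBG}, $\cM$ embeds in the maximal globally hyperbolic future development of the data. Suppose that this development contains a point $q\notin\cM$. A timelike curve from $\Sigma_1$ to $q$ must leave $\cM$, so it contains points of $\cM$ with arbitrarily large $t$. The incoming ray through such a point starts on $\Sigma_1$ at a radius at least $t-1$. The causal past of $q$ then meets $\Sigma_1$ in a non-compact set, which contradicts global hyperbolicity. This proves (ii).

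We next show that
\begin{equation}\label{ell:lower}
\ell(t)\ge\Lambda(t)^{4/5}.
\end{equation}
Let the maximum $\Lambda=\Lambda(t)$ be attained at $r_*\ge1$, and consider the annulus $\Lambda^2r_*\le r\le4\Lambda^2r_*$. By \eqref{osc} and the inequality $\sqrt{Es}\le\frac s{10}+\frac52E$, on this annulus we have
\[
\log\Lambda\ge\gamma\ge\log\Lambda-\sqrt{E\log(4\Lambda^2)}\ge\tfrac45\log\Lambda-1.
\]
Take $p\in\Sigma_t$ with $r=2\Lambda^2r_*$, and let $\Gamma$ be a loop through $p$ as in \eqref{ell:def}. If $\Gamma$ leaves the annulus, its length is at least $\Lambda^{-1}\cdot\Lambda^2r_*\ge\Lambda$, because $e^{-\gamma}a\ge\Lambda^{-1}$ there. If it stays in the annulus, its length is at least
\[
\int_\Gamma e^\gamma|dy|\ge2\pi e^{-1}\Lambda^{4/5}.
\]
This proves \eqref{ell:lower}.

By \eqref{ell:lower} and Lemma \ref{lem:charge}, $\ell(t)^{-5}\ls\ve^{-2}\mu(t)$. Lemma \ref{lem:radiation} and $E\ls\ve^2$ now give \eqref{thm1:mean}, and hence the lower bound in \eqref{thm1:growth}.

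For the upper bounds, \eqref{osc} with $r'=t$ gives $|\gamma|+|\psi|\ls\ve\sqrt{\log t}$ for $r\ge1$. Together with \eqref{basic:bounds}, this proves the estimate for $\bg-\bg_0$. It also shows that each point with $r\ge1$ lies on an admissible loop in its own copy of $K$, of length at most $3e^{C\ve\sqrt{\log t}}\diam K$. A point with $r<1$ can be joined to $r=1$ by a radial segment of length at most $e^E$, since $\gamma\ge0$. This gives the upper bound in \eqref{thm1:growth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that \eqref{cor1:ineq} holds. For $z\in\R^2\times K$, the curve $s\mapsto\Phi(s,z)$ is timelike, starts on $\p\cM=\Sigma_1$, and leaves every compact set. It is therefore future directed and inextendible. So it crosses a given $\Sigma_t$ exactly once and transversally, say at $s=s(z)$. The map $\iota(z)=\Phi(s(z),z)$ is a diffeomorphism from $\R^2\times K$ onto $\Sigma_t$, and by \eqref{cor1:ineq},
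\[
\iota^*\bg\le\lambda\big(|dx|^2+g_K\big).
\]
The closed form $\iota^*dy$ is not exact. Hence, for every base point, it has a non-zero integral over some loop of length at most $3\diam K$ in the metric $|dx|^2+g_K$. It follows that $\ell(t)\le3\sqrt\lambda\diam K$ for all $t$, which contradicts \eqref{thm1:growth}.

Finally, if $\sup_\cM|\Phi^*\bg-\bg_0|=\delta<1$, then \eqref{cor1:ineq} holds with $\lambda=(1-\delta)^{-1}$. This proves the last assertion.
\end{proof}

\end{document}
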